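\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\BV}{\mathbb V}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm U}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
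\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Kloosterman sums in the arithmetic fundamental lemma]{Kloosterman sums, Calabi--Yau varieties and the arithmetic fundamental lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the intersection numbers in the arithmetic fundamental lemma admit no elementary formula. For $\U(n)\times\U(n+1)$ with $n\geq5$, they include, up to a polynomial in $q$ and a power of $q$, the point counts of Calabi--Yau varieties of dimension $n-4$. For $n\geq7$ they cannot be expressed through point counts of curves. These results come from a closed formula for Jacquet--Rallis orbital integrals, valid in every rank and over every non-archimedean local field. The formula determines the largest ideal on which the germ expansion holds, and identifies the error on its boundary with a sum of products of Kloosterman sums.
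\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{arithmetic fundamental lemma} (AFL) of W. Zhang \cite{WZ12} is the basic local identity in the relative trace formula approach to the arithmetic Gan--Gross--Prasad conjecture. It equates an intersection number on a unitary Rapoport--Zink space with the derivative of a Jacquet--Rallis orbital integral \cite{JR}. For odd $p$ it is a theorem, by W. Zhang \cite{WZ21}, Mihatsch--Zhang \cite{MZ} and Z. Zhang \cite{ZZ}. These proofs compare the two sides without evaluating either one.

Explicit values are known in special situations:
\begin{itemize}
\item in low rank, by W. Zhang \cite{WZ12};
\item for minuscule elements, by Rapoport--Terstiege--Zhang \cite{RTZ} and He--Li--Zhu \cite{HLZ};
\item for elements generating a maximal order, by Mihatsch \cite{Mih}.
\end{itemize}
All these values are \emph{elementary}. They are polynomials in the residue cardinality $q$, depending on valuations and on factorization types over the residue field. The same holds in every rank for two neighbouring families: the Kudla--Rapoport intersection numbers \cite{CY,LZ}, and the orbital integrals of tame elements of $\GL_n$ \cite{KT}. For other classical groups it fails, since Bernstein--Kazhdan \cite{KL} and Hales \cite{Hal} found elliptic and hyperelliptic curves in their orbital integrals. This leaves the following question. We do not know of a conjecture in print in either direction.

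\begin{question}
Are the intersection numbers in the AFL elementary? If not, can they be expressed through point counts of curves, or of varieties of bounded dimension?
\end{question}

Our first aim is to answer all three parts in the negative. Our second aim is the tool for doing so, an exact evaluation of Jacquet--Rallis orbital integrals on an open set of orbits in every rank.

\subsection{Intersection numbers and Calabi--Yau varieties}

Let $E/F$ be an unramified quadratic extension of $p$-adic fields with $p$ odd. Write $O,\varpi,v$ and $k=\BF_q$ for the integers, a uniformizer, the valuation and the residue field of $F$. Fix $\tau\in O_E^\times$ with $\bar\tau=-\tau$.

Let $\CN_n$ be the unitary Rapoport--Zink space of signature $(1,n-1)$ and self-dual level, and let $\BV_n$ be the non-split hermitian space of dimension $n$. For a regular semisimple pair $(g,w)\in\U(\BV_n)\times\BV_n$, let $\Int(g,w)$ be the intersection number of the derived fixed locus of $g$ with the Kudla--Rapoport divisor of $w$ \cite{Liu,WZ21}. For regular semisimple $g'\in\U(\BV_{n+1})$, let $\Int(g')$ be the intersection number of $\CN_n$ and $(1,g')\CN_n$ in $\CN_n\times\CN_{n+1}$ \cite{WZ12}.

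Distinct elements $x_1,\dots,x_n\in O$ and elements $h_1,\dots,h_n\in F^\times$ define a hermitian space and a regular semisimple pair:
\begin{equation}\label{eq:pair}
V=\bigl(E^n,\diag(h_i)\bigr),\qquad g=\diag\Bigl(\frac{1+\tau x_i}{1-\tau x_i}\Bigr),\qquad w=(1,\dots,1).
\end{equation}
Let $4\leq m<n$. Choose $\xi_1,\dots,\xi_m\in O$ distinct modulo $\varpi$, and $c=(c_1,\dots,c_m)\in(O^\times)^m$. Put
\begin{equation}\label{eq:data}
x_i=\varpi\xi_i,\qquad h_i=\varpi^{m-3}c_i\prod_{j\leq m,\ j\neq i}(\xi_i-\xi_j)\qquad(1\leq i\leq m).
\end{equation}
Let $x_{m+1},\dots,x_n$ be units, distinct modulo $\varpi$. Put $h_{m+1}=\varpi$, and $h_i=1$ for $i>m+1$. Then $\sum v(h_i)=m(m-3)+1$ is odd, so $V\cong\BV_n$. Finally, consider the variety
\[
Y_c=\Bigl\{(z_1:\dots:z_m)\in\BP^{m-1}\ \Big|\ \prod z_i\neq0,\quad\sum z_i=0,\quad\sum c_i/z_i=0\Bigr\}.
\]
In characteristic zero and for general $c$, it is open in a smooth projective variety of dimension $m-3$ with trivial canonical bundle. For $m=6$ one obtains the threefolds of Hulek--Verrill \cite{HV}.

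\begin{theorem}\label{thm:int}
For each $m\geq4$ there is a polynomial $A_m$ with rational coefficients, depending only on $m$, such that for all the above choices
\[
\Int(g,w)=A_m(q)+(-1)^m\,q^{\binom{m-1}2}\,\#Y_c(k).
\]
This integer equals $\Int(g')$ for some regular semisimple $g'\in\U(\BV_{n+1})$. It is also the common value of the two sides of the Jacquet--Rallis fundamental lemma at the rank $m$ orbit defined by \eqref{eq:data}.
\end{theorem}

To make the Question precise, we let $p$ vary. Take $F=\BQ_p$, $\varpi=p$, $\xi_i=i$, and $x_i=i$ for $i>m$. For $c\in(\BZ\setminus\{0\})^m$ we obtain an intersection number $I_c(p)$ for all large $p$. A \emph{point count of dimension $\leq d$} is a function $p\mapsto\#W(\BF_p)$, where $W$ is a separated scheme of finite type over $\BZ$ with $\dim W_\BQ\leq d$. We identify functions that agree for all large $p$. The elementary functions are the $\BQ[p]$-linear combinations of point counts of dimension $\leq0$.

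\begin{theorem}\label{thm:non}
\begin{enumerate}
\item Let $m\geq4$. For all $c$ outside a proper Zariski closed set, $I_c$ is not a $\BQ[p]$-linear combination of point counts of dimension $\leq m-4$.
\item Let $m=6$ and $c=(1,\dots,1)$. Let $b_p$ be the $p$-th coefficient of the weight $4$ newform $\bigl(\eta(z)\eta(2z)\eta(3z)\eta(6z)\bigr)^2$. Then $I_c(p)+p^{10}b_p$ is a polynomial in $p$. The function $I_c$ does not lie in the $\BQ$-algebra generated by the point counts of dimension $\leq1$.
\end{enumerate}
\end{theorem}

So for $n\geq5$ the intersection numbers for $\U(n)\times\U(n+1)$ are not elementary, and a linear expression for them in point counts needs varieties of dimension at least $n-4$. For $n\geq7$, no polynomial expression in point counts of curves is possible.

\subsection{The boundary of the germ expansion}

An orbit on the analytic side is described by two polynomials $P$ and $Q$, with $P$ monic. Its orbital integral is, up to normalization, the polynomial $Z(t)$ that counts by colength the ideals of $R=O[x]/(P)$ containing $Q$.

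Suppose that $P$ is separable. For $Q$ close enough to $0$, orbital integrals have a germ expansion indexed by the factorizations of $P$; see Xiao \cite{Xiao}. Suppose further that $R$ is local and not maximal. Let $\ff$ be its conductor, and let $\fp$ be the radical of its normalization.

\begin{theorem}[see Theorem \ref{thm:main} and Corollary \ref{cor:sharp}]\label{thm:intro}
The germ expansion of $Z(t)$ holds for $Q\in\ff^2\fp^{-1}$, and on no larger fractional ideal of the normalization. For $Q\in\ff^2\fp^{-2}$ its error is given by an explicit sum of products of Kloosterman sums.
\end{theorem}

\subsection{The method}

We write $Z(t)$ as a finite sum, over $R$-lattices $L$, of torus orbital integrals of $1_L\otimes1_{L^\perp}$. The germ expansion of such a term is exact as soon as $Q$ is small compared with the periods of the two factors. Every non-principal lattice has a larger group of periods than $R$ has (Lemma \ref{lem:width}). On the boundary, therefore, only principal lattices contribute to the error, and Fourier inversion computes their contribution.

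Lemma \ref{lem:width} bounds the supports of a function and of its Fourier transform. Bounds of this kind were used by Beuzart-Plessis \cite{BP} and Z. Zhang \cite{ZZ} to prove identities between Jacquet--Rallis integrals. The reduction of ideal counts to Tate integrals is the one used for zeta functions of orders by Yun \cite{Yun13}.

\subsection{Further directions}

We do not determine the least rank in which elementary formulas fail. The orbital integrals for $n=3$ and the intersection numbers for $n=3,4$ are not decided here. We have no closed formula outside $\ff^2\fp^{-2}$. Our proof of Theorem \ref{thm:int} passes through the AFL, so it does not locate $Y_c$ in the geometry of $\CN_n$.

In \S\ref{sec:ideals} we translate both fundamental lemmas into ideal counts. The closed formula is proved in \S\ref{sec:boundary}. In \S\ref{sec:ordinary} we specialize it and prove Theorem \ref{thm:int}. Theorem \ref{thm:non} is proved in \S\ref{sec:motives}.

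\subsection*{Notations and conventions}
\begin{itemize}
\item Except where $E$ appears, $F$ is any non-archimedean local field.
\item The additive character $\psi$ of $F$ is trivial on $O$ and non-trivial on $\varpi^{-1}O$. It induces the character $\psi_0(z)=\psi(z/\varpi)$ of $k$. We put $\Kl(a)=\sum_{z\in k^\times}\psi_0(z+a/z)$.
\item For two $O$-lattices in one vector space, $[L:L']$ is the length of $L/(L\cap L')$ minus the length of $L'/(L\cap L')$.
\end{itemize}

\section{Orbital integrals as ideal counts}\label{sec:ideals}

In this section we introduce $Z(t)$ and state the forms of the fundamental lemmas that we use.

\subsection{Analytic side}

Let $X\in\End(F^n)$ have characteristic polynomial $P\in O[x]$. Let $u\in F^n$ and $u^*\in(F^n)^*$ both be cyclic for $X$. Define
\begin{equation}\label{eq:Z}
Z(t)=\sum_Lt^{[L:O[X]u]},
\end{equation}
where $L$ runs over the lattices with $XL\subseteq L$, $u\in L$ and $u^*(L)\subseteq O$.

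Put $R=O[x]/(P)$ and $K=R\otimes F$. Define $Q$ by $Q/P=u^*(x-X)^{-1}u$. Its class in $K$ is invertible. Let $\lambda:K\to F$ take the coefficient of $x^{n-1}$ in the basis $1,\dots,x^{n-1}$. For a lattice $L\subseteq K$ put $L^\perp=\{z\mid\lambda(zL)\subseteq O\}$. Let $\CL$ be the set of $R$-stable lattices in $K$. The following description is standard; compare \cite{Yun11}.

\begin{lemma}\label{lem:ideals}
We have $R^\perp=R$ and
\[
Z(t)=\sum_{L\in\CL}t^{[L:R]}\,1_L(1)\,1_{L^\perp}(Q)=\sum_{I}t^{[R:I]},
\]
where $I$ runs over the ideals of $R$ containing $Q$.
\end{lemma}

\begin{proof}
The matrix $(\lambda(x^{i+j}))_{0\leq i,j<n}$ is integral and anti-triangular, with ones on the antidiagonal. Hence $R^\perp=R$. Identify $K$ with $F^n$ by $y\mapsto y(X)u$. The number $\lambda(Qx^j)$ is the coefficient of $x^{-j-1}$ in the expansion of $Q/P$ at infinity, which is $u^*X^ju$. So $u^*$ becomes $y\mapsto\lambda(Qy)$, and this gives the first sum. The second follows on putting $I=L^\perp$.
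\end{proof}

\subsection{Geometric side}

Let $(V,g,w)$ be as in \eqref{eq:pair}. Let $Z(t)$ be attached to
\[
X=\diag(x_i),\qquad u=(1,\dots,1),\qquad u^*=(h_1,\dots,h_n).
\]

\begin{proposition}\label{prop:AFL}
\begin{enumerate}
\item If $\sum v(h_i)$ is even, then $Z(-1)$ is the number of $g$-stable self-dual lattices in $V$ containing $w$.
\item If $\sum v(h_i)$ is odd, then $\Int(g,w)=Z'(-1)$.
\item If moreover $\sum h_i\in O$, then $\Int(g,w)=\Int(g')$ for some regular semisimple $g'\in\U(\BV_{n+1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\gamma=(1+\tau X)(1-\tau X)^{-1}$. Then $\gamma\bar\gamma=1$ and $u^*\gamma^ju=(g^jw,w)$ for all $j$, so $(\gamma,u,u^*)$ matches $(g,w)$. The eigenvalues of $1-\tau X$ and of $1+\gamma=2(1-\tau X)^{-1}$ are units. Hence $O_E[\gamma]=O_E[X]$.

Put $l=[O^n:O[X]u]$. The transfer factor of $(\gamma,u,u^*)$ is $(-1)^l$. The orbital integral of the unit function is therefore
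\[
\Orb(s)=(-1)^l\sum_L(-q^{-s})^{[O^n:L]}=q^{-ls}Z(-q^s),
\]
with $L$ as in \eqref{eq:Z}. The fundamental lemma \cite{Yun11,BP,ZZ} says that $\Orb(0)$ is the lattice count in (1) if $V$ is split, and is $0$ otherwise. In the second case the AFL \cite[Theorem 1.4]{ZZ} says that $\Orb'(0)=-\Int(g,w)\log q$. This proves (1) and (2).

For (3), write $\BV_{n+1}=V\oplus Ee$ with $(e,e)=1$. We use the reduction by the relative Cayley map \cite[\S3.2, \S6.3]{ZZ}. It says the following. Let $g'=\left(\begin{smallmatrix}g_{11}&g_{12}\\g_{21}&d\end{smallmatrix}\right)$ be unitary with $1-d\in O_E^\times$, and suppose that the pair
\[
\bigl(g_{11}+g_{12}g_{21}/(1-d),\ g_{12}/(1-d)\bigr)
\]
is regular semisimple. Then so is $g'$, and the two have the same intersection number.

Since $(w,w)\in O$, the element $\beta=\tau+(1+(w,w))/2$ is a unit. Its trace is $(w-e,w-e)$, so
\[
\sigma(y)=y-\beta^{-1}(y,w-e)(w-e)
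\]
is unitary. For $g'=\sigma\circ(g\oplus1)$ we find $1-d=\beta^{-1}$, and the above pair is $(g,w)$.
\end{proof}

\section{The germ expansion and its boundary}\label{sec:boundary}

In this section we prove the closed formula. We assume that $P$ is separable and that $R$ is local and not maximal. The last two assumptions are harmless: $Z(t)$ is multiplicative over the local factors of $R$, and a maximal factor contributes a finite geometric series.

\subsection{The formula}

Let $\fm$ be the maximal ideal of $R$ and $\kappa=R/\fm$. Factor $P=P_1\cdots P_r$ into monic irreducibles, so that $K=\prod K_i$. Write $O_i,\fp_i,v_i$ for the integers, maximal ideal and normalized valuation of $K_i$. Let $q_i=q^{d_i}$ be its residue cardinality, and put $t_i=t^{d_i}$. Put $O_K=\prod O_i$, $\fp=\prod\fp_i$ and $\delta=[O_K:R]$.

Since $R^\perp=R$, the conductor of $R$ is
\[
\ff=O_K^\perp=\prod\fp_i^{f_i}.
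\]
Here $f_i\geq1$, because $\ff\subseteq\fm\subseteq\fp$. Write $\Psi=\psi\circ\lambda=\prod\Psi_i$. Then $\Psi_i$ is trivial on $\fp_i^{f_i}$ and non-trivial on $\fp_i^{f_i-1}$.

For $S\subseteq\{1,\dots,r\}$ put $P_S=\prod_{i\in S}P_i$, $R_S=O[x]/(P_S)$, $K_S=\prod_{i\in S}K_i$ and $\nu_S=\sum_{i\in S}d_iv_i$. We omit $S$ when it is the whole set. Let
\[
\zeta_S(t)=\sum_It^{[R_S:I]},\qquad\zeta_\emptyset=1,
\]
where $I$ runs over the ideals of finite colength in $R_S$. This is a rational function by \eqref{eq:zeta} below. The \emph{germ} is
\[
G(t)=\sum_{S\sqcup T=\{1,\dots,r\}}q^{v(\Res(P_S,P_T))}\,t^{\nu_T(Q)}\,\zeta_S(t)\,\zeta_T(t^{-1}).
\]

Now assume $Q\in\ff^2\fp^{-2}$. Put
\[
s_i=v_i(Q)-2f_i+2\geq0,\qquad B=\{i\mid s_i=0\},\qquad
e_i=(q_i-1)\frac{t_i-t_i^{s_i}}{1-t_i}-1-t_i^{s_i}.
\]
For $i\in B$ we have $e_i=-q_i-1$. For $i\in B$ and $a\in R^\times$ define the Kloosterman sum
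\[
\Kl_i(a)=\sum_y\Psi_i(y+aQ/y),
\]
where $y$ runs over representatives of the non-zero classes in $\fp_i^{f_i-1}/\fp_i^{f_i}$. It depends only on the image of $a$ in $\kappa^\times$.

\begin{theorem}\label{thm:main}
For $Q\in K^\times\cap\ff^2\fp^{-2}$ we have
\[
Z(t)=G(t)+\frac{q^\delta}{\#\kappa}\,\prod_{i=1}^r\frac{t_i^{f_i-1}}{q_i}\,\prod_{i\notin B}e_i\,
\sum_{a\in\kappa^\times}\Bigl(\prod_{i\in B}\Kl_i(a)-\prod_{i\in B}(-q_i-1)\Bigr).
\]
\end{theorem}

\begin{corollary}\label{cor:sharp}
Let $\mathfrak a$ be a fractional $O_K$-ideal. Then $Z=G$ for all $Q\in\mathfrak a\cap K^\times$ if and only if $\mathfrak a\subseteq\ff^2\fp^{-1}$.
\end{corollary}

\begin{proof}
If $Q\in\ff^2\fp^{-1}$, then $B$ is empty and the sum over $a$ vanishes. If $\mathfrak a\not\subseteq\ff^2\fp^{-1}$, then $\mathfrak a$ contains an invertible $Q\in\ff^2\fp^{-2}$ with $B\neq\emptyset$. The sum over $a$ is then non-zero, because $|\Kl_i(a)|\leq q_i-1$. No $e_i$ is zero, so $Z\neq G$.
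\end{proof}

The rest of the section is the proof of Theorem \ref{thm:main}.

\subsection{Torus orbital integrals}

Give each $O_i^\times$ volume $1$. For a Schwartz function $\phi$ on $K_i\times K_i$ put
\begin{align*}
J_i(\phi)&=\int_{K_i^\times}\phi(y,Q/y)\,t_i^{v_i(y)}\,d^\times y,\\
\Gamma_i(\phi)&=\int_{K_i^\times}\phi(y,0)\,t_i^{v_i(y)}\,d^\times y+t_i^{v_i(Q)}\int_{K_i^\times}\phi(0,z)\,t_i^{-v_i(z)}\,d^\times z.
\end{align*}
Each integral in $\Gamma_i$ ends in a geometric series, and we read it as a rational function of $t$. Let $J=\bigotimes J_i$ and $\Gamma=\bigotimes\Gamma_i$. These are linear forms on the Schwartz functions on $K\times K$.

\begin{lemma}\label{lem:torus}
If $\phi$ is invariant under translation by $\ff\fp^{-1}\times\ff$, or by $\ff\times\ff\fp^{-1}$, then $J(\phi)=\Gamma(\phi)$.
\end{lemma}

\begin{proof}
The function $\phi$ is a finite sum of pure tensors with the same invariance. So we may work with one field and omit the index $i$. Then $\phi$ is invariant under $\fp^\alpha\times\fp^\beta$, where $v(Q)\geq2f-2=\alpha+\beta-1$. If $v(y)<\alpha$, then $v(Q/y)\geq\beta$. Splitting the integral at $v(y)=\alpha$ gives
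\[
J(\phi)=\int_{v(y)<\alpha}\phi(y,0)\,t^{v(y)}d^\times y+t^{v(Q)}\int_{v(z)\leq v(Q)-\alpha}\phi(0,z)\,t^{-v(z)}d^\times z.
\]
On both omitted ranges $\phi$ equals $\phi(0,0)$. Therefore
\[
\Gamma(\phi)-J(\phi)=\phi(0,0)\Bigl(\frac{t^\alpha}{1-t}+\frac{t^{\alpha-1}}{1-t^{-1}}\Bigr)=0.\qedhere
\]
\end{proof}

\subsection{Reduction to principal lattices}

Choose uniformizers of the $K_i$, and let $\Lambda\cong\BZ^r$ be the subgroup of $K^\times$ that they generate. It acts freely on $\CL$. A set of representatives is
\[
\CL_0=\{L\in\CL\mid LO_K=O_K\}.
\]
This set is stable under $O_K^\times$. It is finite, since $\ff=\ff L\subseteq L\subseteq O_K$ for $L\in\CL_0$. We have $(y^{-1}L)^\perp=yL^\perp$ and $[y^{-1}L:R]=[L:R]+\nu(y)$. So Lemma \ref{lem:ideals} unfolds to
\begin{equation}\label{eq:unfold}
Z(t)=\sum_{L\in\CL_0}t^{[L:R]}\,J(1_L\otimes1_{L^\perp}).
\end{equation}

\begin{lemma}\label{lem:width}
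Let $L\in\CL_0$. Then $L^\perp\supseteq\ff$. Moreover, either $L\supseteq\ff\fp^{-1}$, or $L=yR$ for some $y\in O_K^\times$.
\end{lemma}

\begin{proof}
The first claim is dual to $L\subseteq O_K$. The product $LL^\perp$ is an $R$-module on which $\lambda$ is integral, so it lies in $R^\perp=R$.

Suppose that $yz\in R^\times$ for some $y\in L$ and $z\in L^\perp$. Then $L\subseteq z^{-1}R=yR\subseteq L$. Hence $L=yR$, and $y\in O_K^\times$ because $L\in\CL_0$.

Otherwise $LL^\perp\subseteq\fm$, since $R$ is local. Then $L^\perp\subseteq L^\perp LO_K\subseteq\fp$, and so $L\supseteq\fp^\perp=\ff\fp^{-1}$.
\end{proof}

By Lemmas \ref{lem:torus} and \ref{lem:width}, we may replace $J$ by $\Gamma$ in \eqref{eq:unfold} for every $L$ that is not of the form $yR$. There are $(O_K^\times:R^\times)$ lattices of that form in $\CL_0$. Each has $[yR:R]=0$ and gives the same values of $J$ and $\Gamma$ as $R$. Thus
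\begin{equation}\label{eq:split}
Z(t)=\sum_{L\in\CL_0}t^{[L:R]}\,\Gamma(1_L\otimes1_{L^\perp})+(O_K^\times:R^\times)\,(J-\Gamma)(1_R\otimes1_R).
\end{equation}
We now identify these two terms with the two terms of Theorem \ref{thm:main}.

\subsection{The germ}

Let $\CL_{0,S}$ be the analogue of $\CL_0$ for $R_S$. By duality, $\zeta_S(t)$ is the sum of $t^{[M:R_S]}$ over the $R_S$-lattices $M$ containing $1$. Unfolding as before gives
\begin{equation}\label{eq:zeta}
\zeta_S(t)=\sum_{M\in\CL_{0,S}}t^{[M:R_S]}\int_{K_S^\times}1_M(y)\,t^{\nu_S(y)}d^\times y.
\end{equation}
In particular $\zeta_S(t)\prod_{i\in S}(1-t_i)$ is a polynomial.

\begin{proposition}\label{prop:germ}
The first term on the right of \eqref{eq:split} is $G(t)$.
\end{proposition}

\begin{proof}
Expanding the tensor product writes $\Gamma$ as a sum over the partitions $S\sqcup T$. Fix one, and put $\rho=v(\Res(P_S,P_T))$. The contribution of $L$ to this partition is
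\begin{equation}\label{eq:ST}
t^{[L:R]+\nu_T(Q)}\int_{K_S^\times}1_M(y)\,t^{\nu_S(y)}d^\times y\int_{K_T^\times}1_{M'}(z)\,t^{-\nu_T(z)}d^\times z,
\end{equation}
where $M=L\cap K_S$ and $M'=L^\perp\cap K_T$. This expression is unchanged by the action of $\Lambda$ on $L$. So we may sum instead over the $L\in\CL$ with $(M,M')\in\CL_{0,S}\times\CL_{0,T}$.

The lattice $M'$ is dual to the projection $N$ of $L$ to $K_T$, so each determines the other. The lattices $L$ with given $M$ and $N$ correspond to the elements $\varphi$ of
\[
\Hom_O(N,K_S/M)=\Hom_O(N,M)\otimes F/O.
\]
Such an $L$ is $R$-stable exactly when $x\varphi=\varphi x$. The map $\varphi\mapsto x\varphi-\varphi x$ on $\Hom_O(N,M)$ has determinant $\pm\Res(P_S,P_T)$. Hence each pair $(M,M')$ comes from exactly $q^\rho$ lattices.

The ideal $R\cap K_S=P_TR_S$ has colength $\rho$ in $R_S$, and likewise with $S$ and $T$ exchanged. Therefore
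\[
[L:R]=[M:R\cap K_S]-[M':R\cap K_T]=[M:R_S]-[M':R_T].
\]
By \eqref{eq:zeta}, the terms \eqref{eq:ST} add up to $q^\rho t^{\nu_T(Q)}\zeta_S(t)\zeta_T(t^{-1})$.
\end{proof}

\subsection{The boundary term}

Fourier inversion on $O_K/R$ shows that $1_R\otimes1_R$ is the average, over $a,a'\in R/\ff$, of the pure tensors
\[
\phi_{a,a'}(y,z)=\Psi(ay+a'z)\,1_{O_K}(y)\,1_{O_K}(z).
\]
Each of them is invariant under $\ff\times\ff$. If $a\in\fm$, then $\phi_{a,a'}$ is also invariant under $\ff\fp^{-1}$ in the first variable, and similarly for $a'$. By Lemma \ref{lem:torus}, only pairs of units contribute to $J-\Gamma$. They form a proportion $(1-1/\#\kappa)^2$ of all pairs.

Fix units $a,a'$, and let $\phi_i$ be the $i$-th factor of $\phi_{a,a'}$. The mean of $\Psi_i(ay)$ over $v_i(y)=j$ is
\[
0\quad(j\leq f_i-2),\qquad-\frac1{q_i-1}\quad(j=f_i-1),\qquad1\quad(j\geq f_i).
\]
Put $\theta(t)=t^{f_i}/(1-t)-t^{f_i-1}/(q_i-1)$. It follows that
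\[
\Gamma_i(\phi_i)=\theta(t_i)+t_i^{2f_i-2+s_i}\,\theta(t_i^{-1})=\frac{t_i^{f_i-1}}{q_i-1}\,e_i.
\]

If $i\notin B$, then $v_i(Q)\geq2f_i-1$. The proof of Lemma \ref{lem:torus}, with $\alpha=\beta=f_i$, gives $J_i(\phi_i)=\Gamma_i(\phi_i)$.

Let $i\in B$. On a shell $v_i(y)=j$ with $j\leq f_i-2$ we have $Q/y\in\fp_i^{f_i}$, so the shell contributes $0$ to $J_i(\phi_i)$. By symmetry the shells with $j\geq f_i$ also contribute $0$. The remaining shell gives
\[
J_i(\phi_i)=\frac{t_i^{f_i-1}}{q_i-1}\,\Kl_i(aa').
\]

The image of $aa'$ is uniformly distributed in $\kappa^\times$. Hence $(J-\Gamma)(1_R\otimes1_R)$ equals
\[
\frac{(1-1/\#\kappa)^2}{\#\kappa-1}\,\prod_{i=1}^r\frac{t_i^{f_i-1}}{q_i-1}\,\prod_{i\notin B}e_i\,\sum_{a\in\kappa^\times}\Bigl(\prod_{i\in B}\Kl_i(a)-\prod_{i\in B}e_i\Bigr).
\]
Comparing additive volumes gives
\[
(O_K^\times:R^\times)=q^\delta\,\frac{\prod_i(1-1/q_i)}{1-1/\#\kappa}.
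\]
Substitute these two expressions and Proposition \ref{prop:germ} into \eqref{eq:split}. This proves Theorem \ref{thm:main}.\qed

\section{Ordinary multiple points}\label{sec:ordinary}

In this section $P=\prod_{i=1}^m(x-\varpi\xi_i)$, with the $\xi_i$ distinct modulo $\varpi$. Thus $K=F^m$ and $\delta=\binom m2$. We show that the germ is polynomial in $q$, and then prove Theorem \ref{thm:int}.

\subsection{The zeta function}

Write $\zeta_m(t)$ for the zeta function of $R$. For $\mu\in\BZ^m$ put
\[
|\mu|=\sum\mu_i,\qquad\mu^+=\sum\max(\mu_i,0),\qquad d(\mu)=\#\{i<j\mid\mu_j-\mu_i\notin\{0,1\}\}.
\]
The cell count in the next proof is the counting form of the paving of Goresky--Kottwitz--MacPherson \cite{GKM}. We include the argument in order to cover mixed characteristic.

\begin{proposition}\label{prop:zeta}
For real $t$ with $1/q<t<1$ we have
\begin{equation}\label{eq:zetam}
\zeta_m(t)=t^{\binom m2}\Bigl(\frac{1-(qt)^{-1}}{1-q^{-1}}\Bigr)^m\sum_{\mu\in\BZ^m}q^{d(\mu)-\mu^+}\,t^{-|\mu|}.
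\end{equation}
There is a polynomial $H_m$ with rational coefficients, depending only on $m$, such that $(1-t)^m\zeta_m(t)=H_m(q,t)$.
\end{proposition}

\begin{proof}
Give $O^m$ volume $1$. For $y\in K^\times$, the sum of $t^{[L:O^m]}$ over the $L\in\CL$ containing $y$ is $t^{-\delta-\nu(y)}\zeta_m(t)$. Integrating over $y\in O^m$ gives
\begin{equation}\label{eq:average}
\sum_{L\in\CL}t^{[L:O^m]}\vol(L\cap O^m)=t^{-\delta}\zeta_m(t)\Bigl(\frac{1-q^{-1}}{1-(qt)^{-1}}\Bigr)^m.
\end{equation}

Let $\mathfrak P$ be the set of integral matrices that are strictly upper triangular modulo $\varpi$. Its $(i,j)$ entries lie in $\varpi^{\epsilon_{ij}}O$, where $\epsilon_{ij}=0$ for $i<j$ and $\epsilon_{ij}=1$ otherwise. The orbits of $1+\mathfrak P$ on lattices are represented by the $L_\mu=\bigoplus\varpi^{\mu_i}O$. On the orbit of $L_\mu$, the summand in \eqref{eq:average} is $t^{-|\mu|}q^{-\mu^+}$. This orbit has
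\[
\prod_{i\neq j}q^{\max(0,\,\mu_i-\mu_j-\epsilon_{ij})}
\]
elements.

Let $D=\diag(\xi_i)$, and let $\mathfrak P'\subseteq\mathfrak P$ consist of the matrices with zero diagonal. A Haar-random $h\in1+\mathfrak P$ is a diagonal matrix times $1+U$, with $U$ Haar-random in $\mathfrak P'$. We have
\[
h^{-1}Dh=D+(1+U)^{-1}[D,U].
\]
Changing $U$ by $U'\in\mathfrak P'\cap\mathfrak P^j$ changes this matrix by $[D,U']$ modulo $\mathfrak P^{j+1}$. The differences $\xi_i-\xi_j$ are units. So the map sending $U$ to the off-diagonal part of $h^{-1}Dh$ is an isometry of $\mathfrak P'$ for the $\mathfrak P$-adic filtration, and it preserves Haar measure.

Now $hL_\mu\in\CL$ if and only if $\varpi h^{-1}Dh\in\End(L_\mu)$. This is a condition on the off-diagonal entries, and it has probability
\[
\prod_{i\neq j}q^{-\max(0,\,\mu_i-\mu_j-\epsilon_{ij}-1)}.
\]
The pairs $i\neq j$ with $\mu_i-\mu_j>\epsilon_{ij}$ number $d(\mu)$. Hence the orbit of $L_\mu$ contains $q^{d(\mu)}$ members of $\CL$, and \eqref{eq:zetam} follows.

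Partition $\BZ^m$ according to the ordering of $0,\mu_1,\dots,\mu_m$, and according to whether each successive gap is $0$, $1$ or at least $2$. The sum in \eqref{eq:zetam} becomes a finite sum of products of geometric series. So $(1-t)^m\zeta_m(t)$ is given by a rational function $H_m(q,t)$ depending only on $m$. Its denominator is a product of factors $q$, $t$, $q-1$, $1-t^a$ and $1-(qt)^a$.

The Laurent coefficients of $H_m$ at $t=0$ are rational functions of $q$ that take integer values at all prime powers $q\geq m$. They are therefore polynomials. At each such $q$, the function $H_m(q,t)$ is a polynomial in $t$ by \eqref{eq:zeta}, and its degree is bounded by that of the numerator of $H_m$. So only finitely many coefficients are non-zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:int}}

Let $Z_m(t)$ be attached to the rank $m$ data \eqref{eq:data}. Since $Q/P=\sum h_i/(x-x_i)$, we have
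\[
Q(x_i)=h_iP'(x_i)=\varpi^{-2}c_i\,P'(x_i)^2.
\]
Lagrange interpolation gives $\lambda(y)=\sum y_i/P'(x_i)$. Hence $f_i=v(P'(x_i))=m-1$ and $v_i(Q)=2m-4$. So every index lies in $B$. The substitution $y=P'(x_i)z/\varpi$ shows that $\Kl_i(a)=\Kl(ac_i)$. Put
\[
S_c=\sum_{a\in k^\times}\prod_{i=1}^m\Kl(ac_i).
\]
Since $\delta-m-1=\binom{m-1}2-2$, Theorem \ref{thm:main} becomes
\begin{equation}\label{eq:Zm}
\begin{split}
Z_m(t)={}&\sum_{j=0}^m\binom mj\,q^{j(m-j)}\,t^{(2m-4)j}\,\zeta_{m-j}(t)\,\zeta_j(t^{-1})\\
&+q^{\binom{m-1}2-2}\,t^{m(m-2)}\bigl(S_c-(q-1)(-q-1)^m\bigr).
\end{split}
\end{equation}

Detecting the two equations of $Y_c$ by additive characters gives
\[
q^2(q-1)\,\#Y_c(k)=\sum_{\alpha,\beta\in k}\ \prod_{i=1}^m\ \sum_{z\in k^\times}\psi_0(\alpha z+\beta c_i/z).
\]
We separate the terms with $\alpha\beta=0$ and obtain
\begin{equation}\label{eq:SY}
S_c=q^2\,\#Y_c(k)-(q-1)^{m-1}-2(-1)^m.
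\end{equation}
By Proposition \ref{prop:zeta}, each $\zeta_j(-1)=2^{-j}H_j(q,-1)$ is a polynomial in $q$ depending only on $j$. So \eqref{eq:Zm} and \eqref{eq:SY} give
\[
Z_m(-1)=A_m(q)+(-1)^m\,q^{\binom{m-1}2}\,\#Y_c(k),
\]
with a polynomial $A_m$ depending only on $m$. By Proposition \ref{prop:AFL}(1), this is the value in the fundamental lemma in rank $m$.

For the rank $n$ data the order is $R\times O^{n-m}$, and every stable lattice splits accordingly. The index $m+1$ contributes the factor $1+t$ to $Z(t)$, and each later index contributes $1$. Thus $Z(t)=(1+t)Z_m(t)$ and $Z'(-1)=Z_m(-1)$. All the $h_i$ lie in $O$. Parts (2) and (3) of Proposition \ref{prop:AFL} complete the proof.\qed

\begin{example}
Let $m=4$, and let $C$ be the plane cubic
\[
\sum z_i=0,\qquad\sum_ic_i\prod_{j\neq i}z_j=0.
\]
It consists of $Y_c$ and six rational points. Expanding \eqref{eq:Zm} gives a palindromic polynomial of degree $16$. Its first eight coefficients are
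\[
1,\quad1,\quad q+1,\quad q^2+q+1,\quad\alpha,\quad\alpha,\quad\beta,\quad\beta,
\]
where $\alpha=q^3+2q^2+q+1$ and $\beta=q^4+q^3+\alpha$. Its middle coefficient is $q^4+\alpha+q^3\#C(k)$. Therefore
\[
\Int(g,w)=(q+1)(q^3+1)+q^3\,\#C(k).
\]
For $c=(1,1,1,4)$ the curve $C$ is an elliptic curve over $\BQ$.
\end{example}

\begin{remark}
Formula \eqref{eq:Zm} also holds for $F=\BF_q((y))$. There it counts the ideals in a planar complete intersection of orders $m$ and $2m-4$. The count is polynomial in $q$ in every colength except the middle one, where $\#Y_c(\BF_q)$ appears.
\end{remark}

\section{Non-existence of simpler formulas}\label{sec:motives}

In this section we prove Theorem \ref{thm:non}. The first part uses Hodge numbers, and the second uses Hodge--Tate weights.

\subsection{Varieties of bounded dimension}

\begin{lemma}\label{lem:CY}
For $c$ outside a proper Zariski closed set, the complex variety $Y_c$ is non-empty. It is open and dense in a smooth projective variety $\overline Y$ of pure dimension $m-3$ with trivial canonical bundle.
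\end{lemma}

\begin{proof}
Eliminating $z_m$ presents $Y_c$ as the hypersurface
\[
\Bigl(\sum_{i<m}z_i\Bigr)\Bigl(\sum_{i<m}c_i/z_i\Bigr)=c_m
\]
in a torus. Its equation is not a monomial, so it is non-empty.

Let $\Pi$ be the permutohedral toric variety of dimension $m-1$. It is smooth and projective. Its boundary divisors $D_S$ are indexed by the proper non-empty subsets $S$ of $\{1,\dots,m\}$. The maps $(z_i)$ and $(1/z_i)$ extend to morphisms $\Pi\to\BP^{m-1}$. They pull the first coordinate hyperplane back to $\sum_{1\in S}D_S$ and $\sum_{1\notin S}D_S$ respectively. The sum of these two divisors is anticanonical.

Take the pullback of a general hyperplane under each morphism. By Bertini's theorem their intersection is smooth of pure dimension $m-3$, with no component in the boundary. By adjunction its canonical bundle is trivial. A torus translation moves the first hyperplane to $\sum z_i=0$.
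\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non}(1)]
For a complex variety $W$, let $\mathrm{HD}(W)\in\BZ[a,b]$ be the Hodge--Deligne polynomial of its compactly supported cohomology. It is additive and multiplicative, and it sends the affine line to $ab$. If $\dim W\leq d$, then it has degree at most $d$ in each variable.

Two separated schemes of finite type over $\BZ$ with the same number of $\BF_p$-points for all large $p$ have the same number of points over every finite field of large characteristic \cite[Theorem 1.3]{Ser}. By Katz's theorem \cite{Kat}, their complex fibers then have the same polynomial $\mathrm{HD}$.

Take $c$ as in Lemma \ref{lem:CY}. Suppose that $I_c$ is a $\BQ[p]$-linear combination of point counts of dimension $\leq m-4$. By Theorem \ref{thm:int}, so is $p^{\binom{m-1}2}\#Y_c(\BF_p)$. Clear denominators, move the negative terms to the other side, and realize the powers of $p$ by affine spaces. The previous paragraph then shows that every monomial $a^ib^j$ in $\mathrm{HD}(Y_c)$ satisfies $|i-j|\leq m-4$.

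On the other hand, $\overline Y\setminus Y_c$ has dimension at most $m-4$. So the coefficient of $a^{m-3}$ in $\mathrm{HD}(Y_c)$ is $(-1)^{m-3}h^{m-3,0}(\overline Y)$. This is non-zero by Lemma \ref{lem:CY}, a contradiction.
\end{proof}

\subsection{Curves}

\begin{proof}[Proof of Theorem \ref{thm:non}(2)]
For $c=(1,\dots,1)$ and $m=6$, the sum $S_c$ is the sixth moment of the Kloosterman sums. By Hulek--Spandaw--van Geemen--van Straten \cite{HSGS} (see also \cite{Eva}), for $p>7$ it equals
\[
5p^4-10p^3-(b_p+9)p^2-5p-1.
\]
By \eqref{eq:Zm}, the difference $I_c(p)-p^8S_c$ is a polynomial in $p$. This proves the first assertion.

Suppose that $I_c$ lies in the algebra generated by the point counts of dimension $\leq1$. The function $p$ is such a point count, so $p^{10}b_p$ lies in this algebra too. Fix a prime $\ell$. Let $\rho$ be the $\ell$-adic representation attached to the newform, normalized so that geometric Frobenius at $p$ has trace $b_p$. Its two Hodge--Tate weights differ by $3$ \cite{Fal}. The form has squarefree level and trivial character, so it has no complex multiplication. Hence $\rho$ and its Tate twist $\rho(-10)$ have Zariski dense image in $\GL_2$ \cite{Rib}.

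Consider a scheme of dimension $\leq1$ over $\BQ$. The constituents of its compactly supported cohomology are Artin representations, their twists by $\BQ_\ell(-1)$, and constituents of $H^1$ of an abelian variety over $\BQ$. We apply Chebotarev's theorem and the linear independence of irreducible characters. They show that $\rho(-10)$ is a subquotient of a tensor power of
\[
N=N_0\oplus\BQ_\ell(-1)\oplus H^1(A_{\overline\BQ},\BQ_\ell),
\]
for some Artin representation $N_0$ and some abelian variety $A$.

Let $\mathcal G$ be the Zariski closure of the Galois image in $\GL(N)$. Then $\rho(-10)$ comes from a surjective homomorphism $\mathcal G\to\GL_2$. So the Galois representation $\End(\rho)$ is a quotient of
\[
\operatorname{Lie}\mathcal G\subseteq\BQ_\ell\oplus\End\bigl(H^1(A_{\overline\BQ},\BQ_\ell)\bigr).
\]
The right side has Hodge--Tate weights in $\{-1,0,1\}$, whereas $\End(\rho)$ has the weight $3$. This contradiction completes the proof.
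\end{proof}

\end{document}
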